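\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{crl}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{Z}_{\ge0}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sT}{\mathsf{T}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Trigonometric solutions of the reflection equation]{Trigonometric solutions of the reflection equation \\ and generalised Satake diagrams}
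\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the invertible solutions of the trigonometric reflection equation at generic $q$, for every affine type and every non-trivial finite-dimensional module. No classical limit is assumed. A solution either intertwines the coideal subalgebra of a generalised Satake diagram, or it is triangular. We determine the conditions on the parameters in the first case. The triangular solutions are obtained from weight-preserving solutions of the first kind by two explicit moves of rank one. For the constant reflection equation of finite type only the first case occurs. This proves the conjectures of Regelskis and Vlaar on symmetrisable reflection matrices. We also show that Sklyanin's dressed matrix generates the coideal subalgebra, up to Cartan elements.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

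\section{Introduction}

Reflection matrices describe integrable boundary conditions. They are the solutions of the reflection equation of Cherednik \cite{Ch84} and Sklyanin \cite{Sk88}. Each of them defines a coideal subalgebra of the underlying quantum group \cite{DM03,KS09}. The twisted Yangians \cite{Ol92,GR16} arise in this way from rational $R$-matrices, and the twisted $q$-Yangians \cite{MRS03} from trigonometric ones.

Much recent work compares these algebras with algebras defined by Satake diagrams. Regelskis did this for the twisted Yangians of split types BI, CI, DI \cite{Re26a} and of quasi-split type DI \cite{Re26b}. Earlier, Kolb did it for the twisted $q$-Yangians of types AI and AII \cite[\S11]{Ko14}. Each comparison begins with a symmetric pair and a reflection matrix chosen to fit it. The uniqueness theorems of Letzter \cite{Le02} and Lu \cite{Lu26} also prescribe the symmetric pair, as the classical limit. This leaves the converse question. Which solutions does the reflection equation have, and do they all come from Satake diagrams?

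In the trigonometric case many solutions are known. Regelskis and Vlaar \cite{RV16} extended the quantum symmetric pairs of Letzter and Kolb to generalised Satake diagrams, and computed their intertwiners in the vector representations of the untwisted classical types. Appel and Vlaar \cite{AV22,AV25}, building on \cite{BW18,BK19}, constructed such solutions for all irreducible modules in the untwisted types. Regelskis and Vlaar conjectured that, in vector representations, generalised Satake diagrams give all invertible solutions that are symmetric up to a diagonal conjugation \cite{RV16}. They made the same conjecture for constant solutions in finite type \cite{RV20}. The classifications known to us solve the equation entry by entry in a vector representation. See \cite{dVGR93,Mu02,RV18} for type A, and \cite{ML06} for lists of regular solutions in the classical types.

This paper answers the question in the trigonometric case, for all types and all non-trivial finite-dimensional modules. The main result, Theorem \ref{T:main}, divides the invertible solutions into two classes. A \emph{reduced} solution intertwines the coideal subalgebra $B_{c,s}(X,\tau)$ of a unique generalised Satake diagram, with parameters subject to explicit conditions. Every other solution is triangular. Its diagonal part is a reduced solution whose diagram has a single orbit of white nodes, and it is obtained from this part by conjugations with $q$-exponentials and with Lusztig's operators. The two conjectures follow (Corollary \ref{C:RV}). For a reduced solution, Corollary \ref{C:gen} identifies the associated twisted $q$-Yangian with $B_{c,s}(X,\tau)$ inside the quantum loop algebra. For an irreducible module of untwisted affine type, Theorem \ref{T:exist} shows that every admissible choice of diagram and parameters occurs exactly once. Only this last theorem uses \cite{AV25}. We do not treat non-invertible solutions or roots of unity.

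A solution need not have an invertible limit at $q=1$, so we work at fixed $q$. We study the largest coideal subalgebra $B$ that the solution intertwines. The key step shows that invertibility forces $B$ to contain each generator $F_i$ modulo the positive Borel subalgebra. We then use the coproduct to determine these elements, following the method of Letzter \cite{Le02} and Kolb \cite{Ko14}. The only obstructions are elements $(E_j+s)\,t_j^{-1}$ of $B$. Such elements are familiar from the work of Heckenberger and Kolb on coideal subalgebras of the Borel part \cite{HK11}. We remove them by gauge transformations, a notion taken from \cite{AV22}, chosen so that the equation does not change.

Section \ref{sec:setup} introduces the reflection equation and the coideal subalgebra of a solution. Section \ref{sec:coideal} determines the coideal subalgebras without obstructions, and Section \ref{sec:moves} removes the obstructions. Section \ref{sec:class} states and proves the classification and its converse.

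\section{The reflection equation and the matrix $S(w)$} \label{sec:setup}

\subsection{Notation}

Let $\K$ be an algebraically closed field of characteristic zero, and let $q\in\K$ be transcendental over $\Q$. We fix compatible powers $q^r$, $r\in\Q$. Let $(a_{ij})_{i,j\in I}$ be an indecomposable Cartan matrix of finite or affine type. Twisted types are allowed. Write $Q$ for the root lattice, $\al_i$ for the simple roots, $\sigma_i$ for the simple reflections and $(\cdot,\cdot)$ for the invariant form.

Let $\La$ be the quotient of $Q\ot\Q$ by the radical of the form. In affine type the radical is spanned by the null root $\delta$. The form is positive definite on $\La$, and the Weyl group acts irreducibly on $\La$. The images of the $\al_i$ in $\La$ are nonzero and distinct. We denote an element of $Q$ and its image by the same symbol.

The Hopf algebra $U$ is generated by $E_i,F_i$, $i\in I$, and by the group algebra $U^0$ of $\La$, with basis $t_\la$. Put $t_i:=t_{\al_i}$, $q_i:=q^{(\al_i,\al_i)/2}$ and $[n]_i:=(q_i^n-q_i^{-n})/(q_i-q_i^{-1})$. The relations are the quantum Serre relations and
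\[
t_\la E_i=q^{(\la,\al_i)}E_it_\la,\qquad t_\la F_i=q^{-(\la,\al_i)}F_it_\la,\qquad [E_i,F_j]=\delta_{ij}\,\frac{t_i-t_i^{-1}}{q_i-q_i^{-1}} .
\]
The coproduct is given by $\Delta(t_\la)=t_\la\ot t_\la$ and
\[
\Delta(E_i)=E_i\ot1+t_i\ot E_i,\qquad \Delta(F_i)=F_i\ot t_i^{-1}+1\ot F_i .
\]
In affine type $U$ is the quantum loop algebra with an enlarged Cartan part. We write $\eps$ for the counit, $\mathsf S$ for the antipode, and $\ad(x)u=x_{(1)}u\,\mathsf S(x_{(2)})$. We refer to \cite{Ja96,Lus93} for the standard facts recalled below.

The algebra $U=\bigoplus_\beta U_\beta$ is graded by $Q$. Let $U^+$ and $U^-$ be generated by the $E_i$ and by the $F_i$, respectively, and put $H:=U^+U^0$. Multiplication identifies $H\ot U^-$ with $U$. Define
\[
p:U\to U^-,\qquad p(uy):=\eps(u)\,y\qquad(u\in H,\ y\in U^-).
\]
The skew derivations $r_i$ of $U^+$ are determined by
\begin{equation}\label{r}
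\Delta(x)=x\ot1+\sum_i r_i(x)\,t_i\ot E_i+\cdots,
\end{equation}
where the omitted terms have second leg in $U^+$ and of height at least two. They satisfy $r_i(xy)=x\,r_i(y)+q^{(\al_i,\beta)}r_i(x)\,y$ for $y\in U^+_\beta$. Their common kernel is $\K$. The assignment
\[
\varrho(E_i)=F_it_i,\qquad \varrho(F_i)=t_i^{-1}E_i,\qquad \varrho(t_\la)=t_\la
\]
defines an involution of $U$ that reverses the product and preserves the coproduct.

A \emph{module} is a finite-dimensional $U$-module $V=\bigoplus_{\mu\in\La}V_\mu$ such that $t_\la$ acts on $V_\mu$ by $q^{(\la,\mu)}$. It is \emph{non-trivial} if it has a nonzero weight. Its weights then span $\La$, so no $E_i$ or $F_i$ acts by zero.

\subsection{The reflection equation} \label{sec:RE}

In affine type, fix a homomorphism $d:Q\to\Q$ with $d(\al_i)\ge0$ and $d(\delta)=1$, and let $\F$ be the field of Puiseux series in $z$ over $\K$. In finite type, put $d=0$ and $\F=\K$. In both cases an element $\beta\in Q$ is determined by $d(\beta)$ and its image in $\La$.

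Throughout, $(V,\pi)$ and $(V',\pi')$ are non-trivial modules of the same dimension. For $x\in U_\beta$ put $\pi_z(x):=z^{d(\beta)}\pi(x)$ and $\pi'_{1/z}(x):=z^{-d(\beta)}\pi'(x)$.

The universal $R$-matrix is $\cR=q^\Omega\sum_\beta\cR_\beta$. Here $\cR_\beta\in U^-_{-\beta}\ot U^+_\beta$, with $\cR_0=1$ and $\cR_{\al_i}=(q_i-q_i^{-1})F_i\ot E_i$. If one tensor factor is a vector of weight $\mu$, then $q^\Omega$ acts as $t_\mu$ on the other. We have
\begin{equation}\label{Rprop}
\cR\,\Delta(x)=\Delta^{\rm op}(x)\,\cR,\qquad(\Delta\ot\id)\cR=\cR_{13}\cR_{23},\qquad(\id\ot\Delta)\cR=\cR_{13}\cR_{12}.
\end{equation}
For modules $V,W$, let $R_{VW}(u)$ be the action of $q^\Omega\sum_\beta u^{d(\beta)}\cR_\beta$ on $V\ot W$.

A \emph{solution} is an invertible element $K=K(z)$ of $\Hom(V,V')\ot\F$ such that
\begin{equation}\label{RE}
\begin{aligned}
&K_1(z)\,R_{V'V}(zw)_{21}\,K_2(w)\,R_{VV}(w/z)\\
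&\qquad\qquad=R_{V'V'}(w/z)_{21}\,K_2(w)\,R_{V'V}(zw)\,K_1(z)
\end{aligned}
\end{equation}
as series in $w$. For $V'=V$ this is Sklyanin's equation. For $V'$ dual to $V$ it is the twisted, or transposed, equation. If $V$ is irreducible, then in these two cases the $R$-matrices may be replaced by their rational normalisations, because the scalar factors cancel. In finite type \eqref{RE} is the constant reflection equation.

Write $K=\sum_{\mu\in\La}K^{[\mu]}$, where $K^{[\mu]}$ maps $V_\nu$ to $V'_{\nu+\mu}\ot\F$. The \emph{support} of $K$ is $\supp K:=\{\mu: K^{[\mu]}\ne0\}$.

\subsection{The coideal subalgebra of a solution} \label{sec:BK}

For $K\in\Hom(V,V')\ot\F$ put
\begin{align*}
\cE(K)&:=\{x\in U: K\,\pi_z(x)=\pi'_{1/z}(x)\,K\},\\
B(K)&:=\{x\in U:\Delta(x)\in\cE(K)\ot U\}.
\end{align*}
Both are subalgebras, and $B(K)$ is the largest right coideal contained in $\cE(K)$. We have $t_\la\in B(K)$ if and only if $\la$ lies in the subspace $\Theta(K):=(\supp K)^\perp$. For $s\in\K$, each of the elements $F_j+s\,t_j^{-1}$ and $(E_j+s)\,t_j^{-1}$ spans a right coideal together with $1$. So it lies in $B(K)$ whenever it lies in $\cE(K)$.

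The formula $x\cdot K:=\pi'_{1/z}(x_{(1)})\,K\,\pi_z(\mathsf S x_{(2)})$ makes $\Hom(V,V')\ot\F$ a module over $\F$, in which $K^{[\mu]}$ has weight $\mu$. We have $b\cdot K=\eps(b)K$ for $b\in B(K)$, and
\begin{equation}\label{inv}
E_j\cdot K=0\iff E_jt_j^{-1}\in\cE(K),\qquad F_j\cdot K=0\iff F_j\in\cE(K).
\end{equation}

Set $L^-(w):=(\id\ot\pi_w)(\cR)$ and $L^+(w):=(\id\ot\pi'_{1/w})(\cR_{21})$. Sklyanin's dressed matrix is
\[
S(w):=L^+(w)\,K(w)\,L^-(w).
\]
Its entries are series in $w$ over $U$. Their coefficients are called the \emph{coefficients of $S(w)$}.

\begin{lemma}\label{L:S}
Let $K$ be invertible.
\begin{enumerate}
\item The span $C$ of the coefficients of $S(w)$ is a right coideal. Moreover, $K$ is a solution if and only if $C\subseteq B(K)$.
\item For each $i\in I$ we have $F_i\in p(C)$ and $F_i\in p(\varrho(C))$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Rprop},
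\begin{equation}\label{DS}
(\Delta\ot\id)\,S(w)=L^+_{23}(w)\,S_{13}(w)\,L^-_{23}(w).
\end{equation}
So $C$ is a right coideal. Equation \eqref{RE} reads
\[
K_1(z)\,(\pi_z\ot\id)(S(w))=(\pi'_{1/z}\ot\id)(S(w))\,K_1(z),
\]
that is, $C\subseteq\cE(K)$. This gives (1).

The coefficients of $L^+(w)$ lie in $H$, and $(\eps\ot\id)L^+(w)=1$. Hence
\[
K(w)^{-1}\,(p\ot\id)\,S(w)=\sum_\beta w^{d(\beta)}(\id\ot\pi)(\cR_\beta).
\]
The coefficients of the left hand side lie in $p(C)$. Take the coefficient of $w^{d(\al_i)}$, and then its component of weight $\al_i$ in $\End V$. The result is a nonzero multiple of $F_i\ot\pi(E_i)$, so $F_i\in p(C)$. Since $\varrho$ reverses products, we also have $(p\varrho\ot\id)S(w)=((p\varrho\ot\id)L^+(w))\,K(w)$. The same argument gives $F_i\in p(\varrho(C))$.
\end{proof}

\begin{remark}\label{R:d}
Another choice of $d$ has the form $d+(h,\cdot)$ with $h\in\La$. Let $z^h$ act on weight $\mu$ by $z^{(h,\mu)}$. Passing to the new grading and replacing $K$ by $z^{-h}Kz^{-h}$ changes neither $\cE(K)$ nor $C$. So the choice of $d$ is immaterial.
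\end{remark}

Let $\sT_j$ be Lusztig's operator $T''_{j,1}$ on modules, and let $T_j$ be the automorphism of $U$ that it implements \cite[\S5.2, \S37.1]{Lus93}. We have $T_j(U_\beta)=U_{\sigma_j\beta}$ and $T_j(F_j)=-t_j^{-1}E_j$.

\begin{lemma}\label{L:bound}
Let $K$ be invertible. There are only finitely many positive real roots $\beta$ for which $\cE(K)\cap U_\beta$ acts on $V$ by a nonzero space of operators. In affine type $\cE(K)\ne U$.
\end{lemma}

\begin{proof}
We may assume that the type is affine. Let $x\in\cE(K)\cap U_\beta$ and $\pi(x)\ne0$. Then $K\pi(x)K^{-1}=z^{-2d(\beta)}\pi'(x)$. So $2d(\beta)$ is at most the sum of the orders of the poles of $K$ and $K^{-1}$ at $z=0$. Only finitely many positive real roots satisfy this bound. On the other hand, every positive real root is the degree of an element $T_{j_1}\cdots T_{j_n}(E_j)$, and such an element does not act by zero. So $\cE(K)\ne U$.
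\end{proof}

\subsection{Generalised Satake diagrams} \label{sec:Satake}

Let $X\subseteq I$ be of finite type, and let $w_X$ be the longest element of its Weyl group. Let $U_X$ be generated by $E_k,F_k,t_k^{\pm1}$ with $k\in X$, and put $U_X^+:=U_X\cap U^+$. For $j\notin X$ set
\[
L_j:=\ad(U_X)E_j=\ad(U^+_X)E_j\subseteq U^+,\qquad L:=\bigoplus_{j\notin X}L_j .
\]
By the Serre relations, $L_j$ is a finite-dimensional irreducible $U_X$-module with lowest weight vector $E_j$. Its highest weight vector is $E^X_j:=T_{w_X}(E_j)$, of degree $w_X\al_j$ \cite[\S3]{Ko14}.

Let $\tau$ be a diagram automorphism with $\tau^2=\id$, $\tau(X)=X$ and $\al_{\tau k}=-w_X\al_k$ for $k\in X$. Let $\Theta\subseteq\La$ be the fixed space of the involution $\theta:=-w_X\tau$. Write $U_\Theta$ for the span of the $t_\la$ with $\la\in\Theta$, and put
\begin{equation}\label{M}
M:=U_XU_\Theta,\qquad M^+:=U_X^+U_\Theta .
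\end{equation}
Given $c_i\in\K^\times$ and $s_i\in\K$ for $i\notin X$, let $B_{c,s}=B_{c,s}(X,\tau)$ be generated by $M$ and the elements
\begin{equation}\label{Bi}
B_i:=F_i+c_i\,E^X_{\tau i}\,t_i^{-1}+s_i\,t_i^{-1}\qquad(i\notin X).
\end{equation}
This is a right coideal subalgebra \cite{Ko14,RV20}. Put
\[
I_{\rm ns}:=\{i\in I:\al_i\perp\Theta\}=\{i\notin X:\tau i=i\text{ and }a_{ik}=0\text{ for all }k\in X\}.
\]
We call the datum $(X,\tau,c,s)$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(A0)] $s_i=0$ for $i\notin I_{\rm ns}$.
\item[(A1)] If $i\notin X$ and $\tau i=i$, then the connected component of $i$ in $X\cup\{i\}$ is not of type $A_2$.
\item[(A2)] If $i\notin X$ and $a_{ik}=0$ for all $k\in X\cup\{\tau i\}$, then $c_i=c_{\tau i}$.
\item[(A3)] If $i,j\in I_{\rm ns}$ and $a_{ij}$ is odd, then
\[
s_j\prod_{n\text{ odd},\ 1\le n\le-a_{ij}}\big((q_i^n+q_i^{-n}-2)\,s_i^2+q_ic_i\,[n]_i^2\big)=0 .
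\]
\end{itemize}
Condition (A1) says that $(X,\tau)$ is a generalised Satake diagram \cite{RV16,RV20}, and (A2) is the usual condition on $c$. The usual condition on $s$ is stronger than (A3): it requires $s_j=0$. For $X=\emptyset$ and $\tau=\id$ the additional values of $s$ were found by Baseilhac and Belliard \cite{BB10}.

\section{Coideal subalgebras without descents} \label{sec:coideal}

In this section $B$ is a right coideal subalgebra of $U$ such that $\Theta:=\{\la: t_\la\in B\}$ is a subspace of $\La$. Put
\[
A:=B\cap H,\qquad X=X(B):=\{k\in I: E_k,F_k,t_k\in B\}.
\]
A \emph{descent} of $B$ is a node $j\notin X$ such that $(E_j+s)\,t_j^{-1}\in B$ for some $s\in\K$.

Conjugation by the $t_\nu$ with $\nu\in\Theta$ decomposes $B$ into $\Theta$-weight spaces. Since the form is positive definite,
\begin{equation}\label{sep}
\text{if }\mu\ne\mu'\text{ and }\mu-\mu'\in\Theta,\text{ then }\mu\text{ and }\mu'\text{ are distinct $\Theta$-weights.}
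\end{equation}

\subsection{Leading terms}

Let $U^-_n$ be the component of $U^-$ of height $n$. The subspaces $HU^-_n$ define a coalgebra grading of $U$, and their partial sums $U_{\le n}$ define an algebra filtration. Let $D_n\subseteq H\ot U^-_n$ be the image of $B\cap U_{\le n}$ in $U_{\le n}/U_{\le n-1}$.

\begin{lemma}\label{L:lead}
We have $D_n=A\ot Y_n$, where $Y_n:=\{y\in U^-_n:1\ot y\in D_n\}$.
\end{lemma}

\begin{proof}
We use the two extreme components of the coproduct. Recall that $\Delta(y)=1\ot y+\cdots+y\ot t_{-\beta}$ for $y\in U^-_{-\beta}$.

Let $b\in B\cap U_{\le n}$ have leading term $\sum_ku_k\ot y_k$, where the $y_k$ form a homogeneous basis of $U^-_n$. Let $y_k^*$ be the dual basis, extended by zero to the other heights. Then $u_k=(\id\ot y_k^*p)\Delta(b)$, so $u_k\in A$. Thus
\[
A\ot Y_n\subseteq D_n\subseteq A\ot U^-_n .
\]
The component of $\Delta(b)$ in $HU_n^-\ot H$ shows that $D_n$ is a right $H$-comodule under
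\[
u\ot y\mapsto u_{(1)}\ot y\ot u_{(2)}t_{-\beta}\qquad(y\in U^-_{-\beta}).
\]
In particular $Y_n$ is graded by $\La$, and $A\ot Y_n$ is a subcomodule.

Suppose that $\bar D:=D_n/(A\ot Y_n)$ is nonzero. The Hopf algebra $H$ is pointed, with group-like elements $t_\la$. So $\bar D$ contains a vector $v\ne0$ with coaction $v\ot t_\la$ for some $\la$. Write $v=\sum_ku_k\ot\bar y_k$, where $u_k\in A$ and the $\bar y_k$ form a basis of $U^-_n/Y_n$ with weights $-\beta_k\in\La$. Then $\Delta(u_k)=u_k\ot t_{\la+\beta_k}$, so $u_k$ is a multiple of $t_{\la+\beta_k}$. Hence $\la+\beta_k\in\Theta$ whenever $u_k\ne0$.

The space $\bar D$ is stable under conjugation and under left multiplication by the $t_\nu$, $\nu\in\Theta$. By \eqref{sep}, a nonzero $\Theta$-weight component of $v$ has the form $t_\nu\ot\bar y$ with $\nu\in\Theta$. So $1\ot\bar y\in\bar D$ and $\bar y\ne0$. This contradicts the definition of $Y_n$.
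\end{proof}

\begin{crl}\label{C:Iwasawa}
Suppose that $F_i\in p(B)$ for all $i\in I$. Then $B$ contains elements $b_i\in F_i+H$, $i\in I$. For any such elements, $B$ is a free left $A$-module on the monomials $b_{i_1}\cdots b_{i_n}$, where $F_{i_1}\cdots F_{i_n}$ runs over a monomial basis of $U^-$.
\end{crl}

\begin{proof}
Choose a basis of each $Y_n$, and lift each basis vector $y$ to $\tilde y\in B$ with leading term $1\ot y$. By Lemma \ref{L:lead} and induction on $n$, the $\tilde y$ span $B$ as a left $A$-module. Since $p(a\tilde y)=\eps(a)\,p(\tilde y)$ for $a\in A$, the $p(\tilde y)$ span $p(B)$. Each $p(\tilde y)$ equals $y$ plus terms of lower height. So an element of $p(B)$ of height one has its top component in $Y_1$. Hence $F_i\in Y_1$, which gives $b_i$. The monomial $b_{i_1}\cdots b_{i_n}$ has leading term $1\ot F_{i_1}\cdots F_{i_n}$. The last assertion now follows from Lemma \ref{L:lead}.
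\end{proof}

\subsection{The Borel part}

From now on $X$ is assumed to be of finite type. We define $M$ and $M^+$ by \eqref{M}. Then $M$ is a Hopf subalgebra of $U$ contained in $B$, and every $t_\la$ normalises it. For $m\in M$ we have $(\ad(m)u)\,t_\la=m_{(1)}(ut_\la)\,t_{-\la}\mathsf S(m_{(2)})t_\la$. Hence
\begin{equation}\label{adstable}
ut_\la\in B\ \Longrightarrow\ (\ad(m)u)\,t_\la\in B\qquad(u\in U,\ m\in M).
\end{equation}
By \eqref{r}, the algebra $A$ is the direct sum of its intersections with the spaces $U^+t_\la$, and
\begin{equation}\label{der}
xt_\la\in B\ \Longrightarrow\ r_i(x)\,t_{\la+\al_i}\in B\qquad(x\in U^+,\ i\in I).
\end{equation}
A nonzero element of $U^+_X$ is taken to a nonzero scalar by some product of the $r_k$, $k\in X$. Since $\al_k\in\Theta$ for $k\in X$, we obtain
\begin{equation}\label{label}
xt_\la\in B\ \Longrightarrow\ \la\in\Theta\qquad(0\ne x\in U_X^+).
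\end{equation}

\begin{lemma}\label{L:prim}
Let $x\in U^+$ and $\la\in\La$. Suppose that $r_i(x)\in U_X^+$ and $r_i(x)\,t_{\la+\al_i}\in B$ for all $i\in I$. Then $xt_\la\in(x_1+s)\,t_\la+M^+$ for some $x_1\in L$ and $s\in\K$. Moreover, $r_k(L)=0$ for $k\in X$.
\end{lemma}

\begin{proof}
Grade $U^+$ by the number of letters $E_j$ with $j\notin X$. The components of $x$ of degree at least two are killed by all $r_i$, so they vanish. Thus $x=x_0+x_1$, where $x_0\in U_X^+$, the element $x_1$ has degree one, and $r_k(x_1)=0$ for $k\in X$.

By the Leibniz rule, the common kernel of the $r_k$ with $k\in X$ is stable under $\ad(U_X^+)$. So it contains $L$. The component of degree one of $U^+$ is $L\,U_X^+$. Write $x_1=\sum_al_ay_a$, where the $l_a$ form a basis of $L$ and $y_a\in U_X^+$. Then $r_k(x_1)=\sum_al_a\,r_k(y_a)$ for $k\in X$. Let $n$ be the largest height that occurs in the $y_a$. If $n>0$, then a suitable product of $n$ operators $r_k$ takes $x_1$ to a nonzero linear combination of the $l_a$. This is impossible, so $x_1\in L$.

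If $x_0$ is not a scalar, then $r_k(x)=r_k(x_0)\ne0$ for some $k\in X$. By \eqref{label} we then have $\la\in\Theta$, so $x_0t_\la\in M^+$.
\end{proof}

\begin{lemma}\label{L:Borel}
If $B$ has no descents, then $A=M^+$.
\end{lemma}

\begin{proof}
By \eqref{label} it is enough to show that $A\subseteq U_X^+U^0$. Suppose not. Choose $\la$ and $x\in U^+\setminus U_X^+$ with $xt_\la\in A$, such that the largest height in $x$ is minimal. By \eqref{der} and minimality, Lemma \ref{L:prim} applies. So $(x_1+s)\,t_\la\in B$ with $0\ne x_1\in L$.

Apply operators $\ad(F_k)$, $k\in X$, until $x_1$ becomes a nonzero vector killed by all of them. By \eqref{adstable} we obtain
\[
\Big(\sum_{j\notin X}a_jE_j+s'\Big)\,t_\la\in B,
\]
with some $a_j\ne0$. By \eqref{der}, $\la+\al_j\in\Theta$ whenever $a_j\ne0$. By \eqref{sep} the corresponding $E_j$ have distinct $\Theta$-weights. So $(E_j+s'')\,t_\la\in B$ for one such $j$. Right multiplication by $t_{-\la-\al_j}\in B$ shows that $j$ is a descent.
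\end{proof}

\subsection{The generators}

\begin{prop}\label{P:gens}
Suppose that $B$ has no descents, and that $F_i\in p(B)\cap p(\varrho(B))$ for all $i\in I$. Then $B=B_{c,s}(X,\tau)$ for unique $\tau,c,s$ as in \S\ref{sec:Satake} satisfying {\rm(A0)}, and $\Theta$ is the fixed space of $-w_X\tau$.
\end{prop}

\begin{proof}
We first bring the elements $b_i$ of Corollary \ref{C:Iwasawa} to a normal form. We then show that their coefficients $c_i$ are nonzero. By Lemma \ref{L:Borel} we have $A=M^+$. Let $\theta$ be the orthogonal involution of $\La$ with fixed space $\Theta$.

\smallskip
{\it The normal form.} Let $i\notin X$. Take the coefficient of $t_i^{-1}$ in the second leg of $\Delta(b_i)$, with respect to the decomposition $U=U^+\ot U^0\ot U^-$. This replaces $b_i$ by an element $F_i+xt_i^{-1}\in B$ with $x\in U^+$. The coefficient of $E_jt_i^{-1}$ then gives
\begin{equation}\label{rx}
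r_j(x)\,t_jt_i^{-1}\in A=M^+\qquad(j\in I).
\end{equation}
By Lemma \ref{L:prim} we may subtract an element of $M^+$ and assume that
\[
b_i=(F_it_i+x_1+s_i)\,t_i^{-1},\qquad x_1\in L,\quad s_i\in\K .
\]
For $k\in X$ the operator $\ad(E_k)$ kills $F_it_i$ and $1$. By \eqref{adstable}, $(\ad(E_k)x_1)\,t_i^{-1}$ lies in $M^+$, so it is zero. Hence $x_1=\sum_{j\notin X}c_{ij}E^X_j$.

The $\Theta$-weight components of $b_i$ that do not contain $F_i$ lie in $M^+$. So $\al_i+w_X\al_j\perp\Theta$ whenever $c_{ij}\ne0$, and we may assume that $s_i=0$ unless $\al_i\perp\Theta$.

Let $c_{ij}\ne0$. All $r_l$ with $l\ne j$ kill $E_j^X$, so $r_j(x_1)=c_{ij}\,r_j(E_j^X)\ne0$. By \eqref{rx}, $\al_j-\al_i\in\Theta$. Hence $\al_i-w_X\al_j\in\Theta$. Together with $\al_i+w_X\al_j\perp\Theta$ this gives
\begin{equation}\label{theta}
\theta(\al_i)=-w_X\al_j .
\end{equation}
This equation determines $j$. So either $x_1=0$, or $x_1=c_iE^X_{\tau i}$ for a unique node $\tau i\notin X$ and some $c_i\ne0$.

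\smallskip
{\it The diagram.} By Corollary \ref{C:Iwasawa}, $B$ is generated by $M$ and the $b_i$ with $i\notin X$. Suppose that $x_1=0$ for some $i$. Then some node $j\notin X$ is not a value of $\tau$. So $B\subseteq U^+_{I\setminus\{j\}}U^0U^-$. But Corollary \ref{C:Iwasawa} for $\varrho(B)$ shows that $B$ meets $t_j^{-1}E_j+U^0U^-$. This is a contradiction. Hence $\tau i$ is defined for all $i\notin X$.

The involution $\theta$ fixes $\al_k$ for $k\in X$, so it commutes with $w_X$. Thus $-w_X\theta$ is an isometric involution of $\La$. It maps $\al_i$ to $\al_{\tau i}$ for $i\notin X$, by \eqref{theta}, and $\al_k$ to $-w_X\al_k$ for $k\in X$. So it comes from a diagram involution $\tau$ as in \S\ref{sec:Satake}, and $b_i$ is the element \eqref{Bi}.

Two elements of $B$ in $F_i+H$ differ by an element of $M^+$. This determines $\tau i$ and $c_i$. It also determines $s_i$, because $t_i\notin M^+$ for $i\in I_{\rm ns}$.
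\end{proof}

\section{The moves of rank one} \label{sec:moves}

A \emph{descent of a solution} $K$ is a descent of $B(K)$. We call $K$ \emph{reduced} if it has no descents. In this section we transform an arbitrary solution into a reduced one.

\subsection{The moves}

For $j\in I$ and $a\in\K$ put
\[
\Phi_j(a):=\varphi_j(aE_j),\qquad \varphi_j(x):=\sum_{n\ge0}\frac{q_j^{-n(n-1)}\,x^n}{(1-q_j^{-2})\cdots(1-q_j^{-2n})}.
\]
This is an invertible operator on every module. The series satisfies $\varphi_j(x)=(1+x)\,\varphi_j(q_j^{-2}x)$. By the $q$-binomial theorem, $\varphi_j(x+y)=\varphi_j(x)\varphi_j(y)$ if $xy=q_j^{-2}yx$. Hence
\begin{gather}
\Phi_j(a)\,t_j^{-1}\,\Phi_j(a)^{-1}=(1+aE_j)\,t_j^{-1},\label{Phi1}\\
\Delta(\Phi_j(a))=(\Phi_j(a)\ot1)\,\varphi_j(a\,t_j\ot E_j).\label{Phi2}
\end{gather}
Here $\Delta$ denotes the action on a tensor product. By \cite[Prop.~5.3.4]{Lus93} there are scalars $\kappa_n$ such that
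\begin{equation}\label{DT}
\Delta(\sT_j)=(\sT_j\ot\sT_j)\sum_{n\ge0}\kappa_n\,F_j^n\ot E_j^n .
\end{equation}
On any finite set of modules, each of $\Phi_j(a)$ and $\sT_j$ acts as an element of $U_{\{j\}}$. For either operator $g$ put $g*K:=\pi'_{1/z}(g)\,K\,\pi_z(g)^{-1}$. We define two \emph{moves}:
\begin{itemize}
\item the \emph{exponential move} $K\mapsto\Phi_j(a)*K$, allowed when $t_j\in\cE(K)$;
\item the \emph{braid move} $K\mapsto\sT_j*K$, allowed when $F_j\in\cE(K)$.
\end{itemize}

\begin{lemma}\label{L:move}
Let $K$ be invertible, and let $K\mapsto g*K$ be an allowed move. Then $g*K$ is a solution if and only if $K$ is a solution.
\end{lemma}

\begin{proof}
By \eqref{Phi2} and \eqref{DT} we have $\Delta(g)=(g\ot1)\,J$, where the first legs of $J$ lie in $\cE(K)$. So $K_1$ intertwines $J$, and $K_2$ intertwines $J_{21}$. Therefore
\[
(g*K)_1=\Delta(g)\,K_1\,\Delta(g)^{-1},\qquad (g*K)_2=\Delta^{\rm op}(g)\,K_2\,\Delta^{\rm op}(g)^{-1}.
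\]
Equation \eqref{RE} has the form $K_1\cR_{21}K_2\cR=\cR_{21}K_2\cR K_1$. By \eqref{Rprop},
\[
\cR\,\Delta(g)=\Delta^{\rm op}(g)\,\cR,\qquad \cR_{21}\,\Delta^{\rm op}(g)=\Delta(g)\,\cR_{21}.
\]
So replacing $K$ by $g*K$ conjugates both sides of \eqref{RE} by $\Delta(g)$.
\end{proof}

\subsection{Removal of descents}

\begin{prop}\label{P:reduce}
Every solution is obtained from a reduced solution by finitely many moves.
\end{prop}

\begin{proof}
We undo one move at each descent, and then show that this process stops.

\smallskip
{\it One step.} Let $j$ be a descent of $K$, with $(E_j+s)\,t_j^{-1}\in\cE(K)$. We claim that $\al_j\notin\Theta(K)$. Otherwise $t_j\cdot K=K$, and $E_j\cdot K=0$ by \eqref{inv}. A highest weight vector of weight zero in a finite-dimensional $U_{\{j\}}$-module is killed by $F_j$. So $j\in X(B(K))$, which is excluded.

Let $s\ne0$, and put $K':=\Phi_j(1/s)^{-1}*K$. By \eqref{Phi1} we have $t_j\in\cE(K')$. So $K$ is obtained from $K'$ by an exponential move, and $K'$ is a solution by Lemma \ref{L:move}. The operator $\Phi_j(1/s)$ is a series in $E_j$ with constant term $1$. Hence $K'$ is the sum of the $K^{[\mu]}$ with $\mu\perp\al_j$. Since $\al_j\notin\Theta(K)$, the support of $K'$ is strictly smaller than that of $K$.

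Let $s=0$, and put $K':=\sT_j^{-1}*K$. Since $T_j(F_j)=-t_j^{-1}E_j$, we have $F_j\in\cE(K')$. So $K$ is obtained from $K'$ by a braid move, and $K'$ is a solution. Its support is $\sigma_j(\supp K)$. By \eqref{inv}, $E_j$ kills every $K^{[\mu]}$. So $(\mu,\al_j)\ge0$ on $\supp K$, and the inequality is strict for some $\mu$. If $\rho(K)$ denotes the sum of the elements of $\supp K$, then
\begin{equation}\label{rho}
(\rho(K),\al_j)>0,\qquad \rho(K')=\sigma_j\,\rho(K).
\end{equation}

\smallskip
{\it Termination.} The cardinality of the support never grows, so only finitely many steps have $s\ne0$. Consider consecutive steps with $s=0$ that start at $K$ and use the nodes $j_1,j_2,\ldots$. Put $\beta_n:=\sigma_{j_1}\cdots\sigma_{j_{n-1}}\al_{j_n}\in Q$. By \eqref{rho} we have $(\rho(K),\beta_n)>0$ for all $n$. If $n$ were the first index with $\sigma_{j_1}\cdots\sigma_{j_n}$ not reduced, then $\beta_n=-\beta_m$ for some $m<n$. This is impossible. So the word is reduced, and the $\beta_n$ are distinct positive real roots.

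The element $T_{j_1}\cdots T_{j_{n-1}}(E_{j_n}t_{j_n}^{-1})$ lies in $\cE(K)\cap U_{\beta_n}$ and does not act on $V$ by zero. By Lemma \ref{L:bound} the sequence $j_1,j_2,\ldots$ is finite.
\end{proof}

\section{The classification} \label{sec:class}

We state the classification in \S\ref{sec:thm} and prove it in \S\ref{sec:adm} and \S\ref{sec:proof}. In \S\ref{sec:gen} we treat the twisted $q$-Yangian of a solution, and in \S\ref{sec:exist} the converse.

\subsection{The theorem} \label{sec:thm}

\begin{thm}\label{T:main}
Let $U$ be of finite or affine type, and let $V$ and $V'$ be non-trivial modules.
\begin{enumerate}
\item If $K$ is a reduced solution of \eqref{RE}, then $B(K)=B_{c,s}(X,\tau)$ for a unique admissible datum with $X=X(B(K))$. Moreover $B(K)\cap H=M^+$.
\item The solutions of \eqref{RE} are exactly the matrices obtained from reduced solutions by finite sequences of moves.
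\item Let $K$ be a solution that is not reduced. Then the type is affine, and $K^{[0]}$ is a reduced solution for which $I\setminus X$ is a single $\tau$-orbit. The matrix $K$ is obtained from $K^{[0]}$ by braid moves at nodes of $X$ and by $m$ exponential moves, where $1\le m\le\dim\La$. There are pairwise orthogonal real roots $\gamma_1,\ldots,\gamma_m$ such that
\[
\{0\}\subsetneq\supp K\subseteq\N\gamma_1+\cdots+\N\gamma_m .
\]
\end{enumerate}
\end{thm}

In (3), order the weights by their pairing with $\gamma_1+\cdots+\gamma_m$. Then $K$ is block triangular, with diagonal part $K^{[0]}$.

\subsection{The parameters} \label{sec:adm}

\begin{lemma}\label{L:adm}
Suppose that $B(K)=B_{c,s}(X,\tau)$, that $B(K)\cap H=M^+$, and that {\rm(A0)} holds. Then the datum is admissible.
\end{lemma}

\begin{proof}
Put $B:=B(K)$. For $i\notin X$ we have $B_i-F_i\in H\setminus M^+$. Hence
\begin{equation}\label{noF}
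F_i\notin\cE(K)\qquad(i\notin X).
\end{equation}

{\it Condition {\rm(A1)}.} Suppose that $\tau i=i$ and that the component of $i$ in $X\cup\{i\}$ is $\{i,k\}$, of type $A_2$. Then $s_i=0$, and $B_i\in U_{\{i,k\}}\cong U_{q_i}(\mathfrak{sl}_3)$. Decompose $\Hom(V,V')\ot\F$ into irreducible modules over this subalgebra, and let $v$ be a component of $K$. Then $v$ is $U_{\{k\}}$-invariant, and $B_i\cdot v=0$. By the branching rule, the $\mathfrak{sl}_2$-invariants of an irreducible $\mathfrak{sl}_3$-module form a line. So $v$ is a weight vector. The two summands of $B_i\cdot v$ have different weights, so $F_i\cdot v=0$. Hence $F_i\cdot K=0$. This contradicts \eqref{inv} and \eqref{noF}.

\smallskip
{\it Condition {\rm(A2)}.} Let $i$ be as in (A2), and put $j:=\tau i$. Then $B_i=F_i+c_iE_jt_i^{-1}$ and $B_j=F_j+c_jE_it_j^{-1}$. A direct computation gives
\[
(q_i-q_i^{-1})\,[B_i,B_j]=c_i\,t_jt_i^{-1}-c_j\,t_it_j^{-1}+(c_j-c_i)\,t_i^{-1}t_j^{-1}.
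\]
This element lies in $M^+$. But $\al_i+\al_j$ is nonzero and orthogonal to $\Theta$, so it is not in $\Theta$. Hence $c_i=c_j$.

\smallskip
{\it Condition {\rm(A3)}.} Let $i,j\in I_{\rm ns}$ and $a_{ij}\in\{-1,-3\}$. Put $\eta_{ij}:=(1-a_{ij})\al_i+\al_j$. Define $Z_{ij}$ in the free algebra $\K\langle x_i,x_j\rangle$ by replacing $u^av^b$ with $x_i^ax_jx_i^b$ in
\begin{equation}\label{Z}
\prod_{n\text{ odd},\ 1\le n\le-a_{ij}}\big(u^2-(q_i^n+q_i^{-n})\,uv+v^2-q_ic_i[n]_i^2\big).
\end{equation}
The elements $B^0_k:=F_k+c_kE_kt_k^{-1}$ satisfy $Z_{ij}(B_i^0,B^0_j)=0$. After expanding \eqref{Z}, this is the Serre relation of split type \cite{BB10,CLW21}. For $a_{ij}=-1$ it reads
\[
(B_i^0)^2B^0_j-[2]_i\,B^0_iB^0_jB^0_i+B^0_j(B_i^0)^2=q_ic_i\,B^0_j .
\]

Consider the homomorphism $\K\langle x_i,x_j\rangle\to\K\langle x_i,x_j\rangle\ot U$ with $x_k\mapsto x_k\ot t_k^{-1}+1\ot B_k^0$. It sends $Z_{ij}$ to $Z_{ij}\ot t_{-\eta_{ij}}+Z'$, where the first legs of $Z'$ are words of multidegree less than $\eta_{ij}$. Substituting $B^0_k$ for $x_k$ gives the coproduct of $Z_{ij}(B_i^0,B^0_j)$, which is zero. The words of multidegree less than $\eta_{ij}$ in $B_i^0,B^0_j$ are linearly independent, because their leading terms in $U^-$ are. So $Z'=0$. Substituting $s_k$ for $x_k$ now gives
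\[
Z_{ij}(B_i,B_j)=Z_{ij}(s_i,s_j)\,t_{-\eta_{ij}}.
\]
This element lies in $M^+$. We have $\eta_{ij}\perp\Theta$ and $(\eta_{ij},\al_i)>0$, so $\eta_{ij}\notin\Theta$. Hence $Z_{ij}(s_i,s_j)=0$, which is (A3).
\end{proof}

\subsection{Proof of the classification} \label{sec:proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $K$ be reduced. By Lemma \ref{L:bound}, the set $X(B(K))$ is of finite type. By Lemma \ref{L:S}, Proposition \ref{P:gens} applies to $B(K)$. With Lemmas \ref{L:Borel} and \ref{L:adm} this gives (1). Part (2) is Lemma \ref{L:move} together with Proposition \ref{P:reduce}.

For (3), choose solutions $K^{(0)},\ldots,K^{(n)}=K$ such that $K^{(0)}$ is reduced and each term is obtained from the previous one by a move that changes it. Here $n\ge1$. Let $(X,\tau,c,s)$ be the datum of $K^{(0)}$.

\smallskip
{\it Step 1: the first move.} A move at a node of $X$ fixes $K^{(0)}$. By \eqref{noF}, no braid move is allowed outside $X$. So the first move is exponential, at a node $j\notin X$ with $\al_j\in\Theta$. Then $\al_j=\theta(\al_j)=-w_X\al_{\tau j}$ in $\La$. So $\al_j+w_X\al_{\tau j}$ is a nonzero element of $Q$ in the radical of the form. Hence the type is affine, and this element is a multiple of $\delta$. It therefore involves every node, so $I=X\cup\{j,\tau j\}$. The space $\Theta$ contains $\al_j$, $w_X\al_{\tau j}$ and the $\al_k$ with $k\in X$. So $\Theta=\La$, that is, $\supp K^{(0)}=\{0\}$.

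\smallskip
{\it Step 2: the later moves.} We prove the following by induction on $l$. The component of weight zero of $K^{(l)}$ is $K^{(0)}$. The support of $K^{(l)}$ lies in $\sum_r\N\gamma_r$ and spans $\sum_r\Q\gamma_r$, where the $\gamma_r$ are pairwise orthogonal real roots, one for each exponential move made so far.

Let the next move be a braid move at $j$. Then $F_j$ kills every weight component of $K^{(l)}$, and in particular $K^{(0)}$. So $j\in X$ by \eqref{noF}, and the move fixes $K^{(0)}$. We replace each $\gamma_r$ by $\sigma_j\gamma_r$.

Let the next move be an exponential move at $j$. Then $\al_j$ is orthogonal to $\supp K^{(l)}$, and so to all $\gamma_r$. The move adds to $K^{(l)}$ terms of weights $\mu+k\al_j$, with $\mu\in\supp K^{(l)}$ and $k\ge1$. At least one of them is nonzero. We adjoin $\al_j$ to the $\gamma_r$. This completes the induction and proves (3).
\end{proof}

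\begin{crl}\label{C:RV}
A solution $K$ is reduced, and hence intertwines $B_{c,s}(X,\tau)$ for an admissible datum, in each of the following cases:
\begin{enumerate}
\item $U$ is of finite type;
\item $V$ and $V'$ have different characters;
\item $V'=V$, and the matrix of $K$ in a weight basis is symmetric up to multiplication by invertible diagonal matrices.
\end{enumerate}
\end{crl}

\begin{proof}
Each hypothesis excludes Theorem \ref{T:main}(3). In the second case $K^{[0]}$ cannot be invertible. In the third, $\supp K=-\supp K$.
\end{proof}

Case (3) gives the conjecture of \cite{RV16}, with the parameters as in \S\ref{sec:Satake}. Case (2) covers the twisted equation for the vector representation of $\widehat{\mathfrak{sl}}_N$, $N\ge3$. Case (1) gives the conjecture of \cite{RV20} on constant solutions, and shows that no symmetry assumption is needed there.

\begin{remark}
In type $A_1^{(1)}$ there are four pairs $(X,\tau)$. The pair $(\emptyset,\id)$ gives the $q$-Onsager algebra. The other three have a single orbit of white nodes. For $V=V'=\K^2$ they give the diagonal solutions, and the moves produce the triangular ones. This is the division of the solutions of \cite{dVGR93} according to which off-diagonal entries vanish.
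\end{remark}

\subsection{The twisted $q$-Yangian} \label{sec:gen}

\begin{crl}\label{C:gen}
Let $K$ be a reduced solution with datum $(X,\tau,c,s)$. The coefficients of $S(w)$ and the $t_\la$ with $\la\in\Theta$ generate $B_{c,s}(X,\tau)$.
\end{crl}

\begin{proof}
Put $B:=B(K)$, and let $B'\subseteq B$ be the right coideal subalgebra that these elements generate. For $j\notin X$, no element $F_j+a\,t_j^{-1}$ lies in $B$, since it differs from $B_j$ by an element of $H\setminus M^+$. So $\varrho(B)$ has no descents. By Lemma \ref{L:Borel}, $B\cap U^0U^-=\varrho(M^+)$.

By Lemma \ref{L:S} and Corollary \ref{C:Iwasawa}, the algebra $B'$ contains elements $F_i+u_i$ and $t_i^{-1}E_i+u_i'$, with $u_i\in H$ and $u'_i\in U^0U^-$. Let $k\in X$. Then $u_k\in M^+$ and $u_k'\in\varrho(M^+)$. The roots $\al_l$ with $l\in X$ are linearly independent elements of $\Theta$. So $-\al_k$ is not a $\Theta$-weight of $M^+$, and $\al_k$ is not one of $\varrho(M^+)$. Hence $F_k,E_k\in B'$, and $M\subseteq B'$. For $i\notin X$ we have $B_i\in F_i+u_i+M^+$, so $B_i\in B'$.
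\end{proof}

\subsection{Existence and uniqueness} \label{sec:exist}

In this subsection $U$ is of untwisted affine type, and $V$ is non-trivial and irreducible. We use two known results.
\begin{itemize}
\item[(a)] An irreducible module remains irreducible over $U^0U^-$ \cite[Prop.~3.5]{HJ12}.
\item[(b)] If $(X,\tau,c,0)$ is admissible, then there are an irreducible module $V'$ and a solution $K$ with $B_{c,0}\subseteq\cE(K)$ \cite{AV25}. Here $V'$ is the twist of $V$ by an automorphism.
\end{itemize}
By (a), an irreducible module is irreducible over $U^-$ alone. Indeed, the torus defined by the weight grading acts on the projective variety of $U^-$-submodules of a given dimension. If this variety is not empty, then it has a fixed point, which is a $U^0U^-$-submodule.

\begin{thm}\label{T:exist}
Every admissible datum is the datum of a reduced solution $K$, for some module $V'$. The module $V'$ is unique up to isomorphism, and $K$ is then unique up to a factor in $\F^\times$.
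\end{thm}

\begin{proof}
We first study the intertwiners of $B_{c,s}$ through their leading coefficients, as in \cite{AV25}. We then pass from $s=0$ to general $s$ by a character. By Remark \ref{R:d} we may assume that $d(\al_k)=0$ for $k\in X$ and $d(\al_i)=e>0$ for $i\notin X$.

\smallskip
{\it Step 1: intertwiners.} Let $K\ne0$ and $B_{c,s}\subseteq\cE(K)$. Let $\bar K$ be the coefficient of the lowest power of $z$ in $K$. The leading terms of the intertwining relations are
\[
\bar K\,\pi(F_k)=\pi'(F_k)\,\bar K\quad(k\in X),\qquad \bar K\,\pi(F_i)=c_i\,\pi'(E^X_{\tau i}t_i^{-1})\,\bar K\quad(i\notin X).
\]
So the kernel of $\bar K$ is a $U^-$-submodule. Hence $\bar K$ and $K$ are invertible. By Schur's lemma, any two such leading coefficients are proportional. Fix a position in which $\bar K$ has a nonzero entry. Every nonzero intertwiner then has a nonzero entry there. So the space of intertwiners is one-dimensional over $\F$.

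Let $j\notin X$. If $(E_j+a)\,t_j^{-1}\in\cE(K)$, then the leading term gives $\pi'(E_jt_j^{-1})\,\bar K=0$, which is false. So $X(B(K))=X$, and $B(K)$ has no descents. If $K$ is a solution, then it is reduced. Its generators \eqref{Bi} differ from the given ones by elements of $B(K)\cap H$. As at the end of the proof of Proposition \ref{P:gens}, its datum is therefore $(X,\tau,c,s)$.

\smallskip
{\it Step 2: a character.} Take $V'$ and $K$ from (b). By Step 1 and Theorem \ref{T:main}, we have $B(K)=B_{c,0}$ and $B_{c,0}\cap H=M^+$. Write $B_i^0$ for the generators of $B_{c,0}$, and put $B^0_k:=F_k$ and $s_k:=0$ for $k\in X$. They satisfy
\[
t_\nu B^0_i=q^{-(\nu,\al_i)}B^0_it_\nu\quad(\nu\in\Theta),\qquad [E_k,B^0_i]=[E_k,F_i]\quad(k\in X).
\]
Let $i\ne j$, and define $\eta_{ij}$ as before. By Corollary \ref{C:Iwasawa}, successive removal of leading terms writes the Serre polynomial in $B_i^0,B_j^0$ as a left $M^+$-combination of words of multidegree less than $\eta_{ij}$. This gives a relation $Z_{ij}=0$ of $\Theta$-weight $-\eta_{ij}$. These relations reduce every element to the basis of Corollary \ref{C:Iwasawa}. So they present $B_{c,0}$ over $M^+$, as in \cite[Thm.~7.1]{Ko14}.

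We claim that $\chi|_{M^+}=\eps$ and $\chi(B_i^0)=s_i$ define a character. By (A0), only the $Z_{ij}$ need to be checked. If neither $i$ nor $j$ lies in $I_{\rm ns}$, then $\chi$ agrees with $\eps$ on all terms of $Z_{ij}$. If exactly one does, then $\eta_{ij}$ is not orthogonal to $\Theta$, and $\chi$ kills every monomial of nonzero $\Theta$-weight.

Let $i,j\in I_{\rm ns}$. The coefficients of $Z_{ij}$ lie in $M^+\cap U_{\{i,j\}}=\K$. If $a_{ij}$ is odd, then $Z_{ij}$ is given by \eqref{Z}, and $\chi(Z_{ij})=0$ by (A3). Let $a_{ij}$ be even. The map $\varrho$, followed by a rescaling of the $E_l$ and $F_l$, is an anti-automorphism that fixes $B_i^0$ and $B^0_j$. So the reversed polynomial $Z_{ij}^{\rm rev}$ is also a relation. Reversal changes the sign of the Serre polynomial. Hence $Z_{ij}+Z^{\rm rev}_{ij}$ involves only words of multidegree less than $\eta_{ij}$, and so it is the zero polynomial. This gives $\chi(Z_{ij})=0$.

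\smallskip
{\it Step 3: existence.} The coefficients of the matrix $S(w)$ of $K$ lie in $B_{c,0}$. Put $K^\chi(w):=(\chi\ot\id)\,S(w)$. These coefficients span a nonzero right coideal of the pointed Hopf algebra $U$. So their span contains some $t_\nu$, and $K^\chi\ne0$.

We have $\Delta(B^0_i)\in B^0_i\ot t_i^{-1}+M^+\ot U$. So the homomorphism $(\chi\ot\id)\Delta$ fixes $M$ and maps $B_i^0$ to $B_i^0+s_it_i^{-1}$. Its image is $B_{c,s}$. For $b\in B_{c,0}$, relation \eqref{Rprop} gives
\[
S(w)\,(\id\ot\pi_w)\Delta(b)=(\id\ot\pi'_{1/w})\Delta(b)\,S(w).
\]
Applying $\chi$ shows that $B_{c,s}\subseteq\cE(K^\chi)$. By Step 1, $K^\chi$ is invertible. Applying $\chi$ to the first leg of \eqref{DS} shows that the coefficients of $L^+(w)K^\chi(w)L^-(w)$ lie in $B_{c,s}$. So $K^\chi$ is a solution by Lemma \ref{L:S}. By Step 1 it is reduced and has the required datum.

\smallskip
{\it Step 4: uniqueness of $V'$.} Suppose that $(V'',\pi'')$ carries a solution with the same datum. Then the representations $\pi'_{1/z}$ and $\pi''_{1/z}$ of $B_{c,s}$ have a nonzero intertwiner. The intertwining relations are linear over $\K(z^e)$, so there is one that is polynomial in $z^e$. Its coefficient $G$ of the highest power of $z$ intertwines all $F_i$. Since $V'$ is irreducible over $U^-$, the map $G$ is invertible, and it spans $\Hom_{U^-}(V',V'')$. So $G$ has a weight. This weight is zero, because the weights of $V'$ and those of $V''$ each sum to zero. A lowest weight vector of weight zero is killed by every $E_i$. Hence $G$ is an isomorphism of $U$-modules.
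\end{proof}

\end{document}
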